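\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Ffrak}{\mathfrak{F}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\Cscr}{\mathscr{C}}
\newcommand{\Bscr}{\mathscr{B}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Cbf}{\mathbf{C}}
\DeclareMathOperator{\diverg}{div}
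\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[Generic absence of flat singularities mod$(2Q)$]{Generic absence of flat singular points for area-minimizing mod$(2Q)$ hypercurrents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{area-minimizing currents mod$(p)$, generic regularity, flat singular points, multiple valued functions, Jacobi fields}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed manifold of dimension $m+1$. We prove that, for a generic smooth metric on $\Sigma$, an $m$-dimensional current that minimizes area in its mod$(2Q)$ homology class has no singular point with a flat tangent cone. There is no restriction on $m$ or $Q$, a fixed boundary is allowed, and conformal perturbations suffice. For an arbitrary metric these points form an $(m-2)$-rectifiable set, by a theorem of Skorobogatova, and this dimension can be attained.
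\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma$ be a closed smooth manifold of dimension $m+1\geq 3$, let $p\geq 2$ be an integer, and fix an $m$-dimensional integer rectifiable current $T_0$ in $\Sigma$. Given a Riemannian metric $g$, we call $T$ a \emph{$g$-minimizer} if it is a representative mod$(p)$ that has least $g$-mass among the currents homologous to $T_0$ mod$(p)$. This covers both the homological problem and the Plateau problem. We follow the terminology of \cite{DLHMS}.

A point of $\spt T\setminus\spt^p(\partial T_0)$ is \emph{regular} if $\spt T$ is an embedded hypersurface near it, and \emph{singular} otherwise. A singular point is \emph{flat} if some tangent cone there is supported in a hyperplane. We write $\Ffrak(T)$ for the set of flat singular points. Almgren's stratification gives no information about this set.

After the work of Federer \cite{Fed} for $p=2$, Taylor \cite{Tay} for $p=3$ and White \cite{W79} for $p=4$, White \cite{W86} showed that a planar tangent cone of multiplicity less than $p/2$ forces regularity. Thus $\Ffrak(T)$ is empty unless $p=2Q\geq 4$, in which case its points have density $Q$. They do occur.

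\begin{example}[cf. \cite{W79,DLHMS}]\label{ex}
Let $h$ be a non-affine solution of the minimal surface equation near $0\in\R^2$ with $h(0)=|\nabla h(0)|=0$. Suitably oriented, the union of its graph with the horizontal plane is area-minimizing mod$(4)$ near the origin, which is a flat singular point. The product with $\R^{m-2}$ has a flat singular set of dimension $m-2$.
\end{example}

For general $Q$, Minter and Wickramasekera \cite{MW} proved that $T$ is a Lipschitz $Q$-valued graph near each point of $\Ffrak(T)$. De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{Fine,Decay} proved that $\Ffrak(T)$ has dimension at most $m-2$, and Skorobogatova \cite{Sk} proved that it is $(m-2)$-rectifiable. Rectifiability was extended to higher codimension in \cite{DMS}, and the dimension bound to a class of stationary varifolds in \cite{KMW}. The local structure at a flat singular point is described in \cite{SSS} when $m=2$, and in \cite{MS} when the nearby singularities of codimension one are immersed. By Example \ref{ex}, the dimension $m-2$ in these results is optimal for general metrics.

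We show that for a generic metric the whole set disappears.

\begin{theorem}\label{thm:main}
Let $m\geq 2$ and $p=2Q\geq4$. The space of smooth metrics on $\Sigma$, with the $C^\infty$ topology, contains a dense $G_\delta$ set of metrics $g$ such that
\[
\Ffrak(T)=\emptyset\qquad\text{for every $g$-minimizer $T$.}
\]
The same is true within each conformal class.
\end{theorem}

There are only countably many moduli and homology classes. Combining Theorem \ref{thm:main} with \cite{W86}, and with the regularity theorem near open books of \cite{Odd} (see also \cite{MW}), we obtain the following.

\begin{corollary}
For a generic smooth metric on $\Sigma$, the following holds for every $p\geq2$ and every minimizer $T$ in a class of $H_m(\Sigma;\mathbb Z_p)$. Every point with a planar tangent cone is regular. Outside Almgren's stratum $\mathcal S^{m-2}$, the singular set is an $(m-1)$-dimensional $C^{1,\alpha}$ submanifold along which $p$ sheets, counted with multiplicity, meet.
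\end{corollary}

We make no claim about the generic size of $\mathcal S^{m-2}$, nor about perturbations of the boundary in a fixed metric.

\subsection{Connection with other generic regularity results}
The known generic regularity theorems for integral hypercurrents \cite{HS,Sm,CMS}, and for free boundaries \cite{FRS,FY}, use a comparison principle to produce ordered families of solutions. They remove the singular set in low dimensions. No such ordering is available mod$(2Q)$, since the sheets of a single minimizer already cross.

The closest result is White's generic transversality theorem \cite{W19} for smooth minimal immersions, which explains why the singularity in Example \ref{ex} is unstable. When $Q\geq3$, however, the sheets need not continue smoothly across the singular set, and they cannot be moved independently (see \cite{MW,MS}). They solve a vectorial free boundary problem which degenerates on $\Ffrak(T)$. In higher codimension, singularities of minimizers can persist under all small changes of metric \cite{Liu}.

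\subsection{Outline of the proof}
The proof is a dimension count. A flat singular point together with its tangent plane has $2m+1$ degrees of freedom. On the other hand, the linearized problem at such a point has $2m+2$ independent solutions that vanish to order at most one. Half of them move the average of the sheets, and half change their separation. So if flat singular points persisted, we could find two nearby minimizers that share such a point and its tangent plane, but whose difference decays slowly there. We show that this is impossible.

There are three ingredients. The first is a mean value inequality for the distance between two minimizers, valid across their flat singular sets (Proposition \ref{prop:mean}). The second is differentiable dependence of the minimizer on the metric at almost every metric (Section \ref{s:metric}). It comes from the concavity of the least mass in the conformal factor, and needs no information on the other singularities of $T$. Such concavity is a familiar source of generic uniqueness \cite{Mane}; here we use second derivatives. The third is a Runge theorem, which produces the $2m+2$ solutions from changes of metric (Proposition \ref{prop:runge}).

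\section{Notation and preliminaries}\label{s:prelim}

From now on $p=2Q\geq4$, and all metrics are at least of class $C^{20}$. We use the following notation.
\begin{align*}
&B_r(x),\ \Cbf_r &&\text{a ball in $\R^m$, and the cylinder $B_r\times\,]-r,r[$ with coordinates $(x,z)$;}\\
&\one &&\text{the vector $(1,\dots,1)\in\R^Q$;}\\
&W &&\text{the cone $\{v\in\R^Q: v_1\leq\dots\leq v_Q,\ \textstyle\sum_iv_i=0\}$;}\\
&\W,\ d_\W &&\text{the double cone $W\cup(-W)$ and its length distance;}\\
&F(x,z,\xi) &&\text{the area integrand of $g$ for graphs, with $F[u]=F(x,u,\nabla u)$.}
\end{align*}
The space $\W$ is nonpositively curved, and $d_\W$ is comparable to the Euclidean distance.

The space of special $Q$-points in $\R$ from \cite{Lin} is isometric to $\R\one\oplus\W$. We therefore write special $Q$-valued maps as
\[
w=(w_1,\dots,w_Q)=\eta\one+v,\qquad \eta\in\R,\quad v\in\W,
\]
and set $\Gamma=\{v=0\}$ and $\Omega_\pm=\{\pm v\in W\}\setminus\Gamma$. The \emph{graph} of a Lipschitz map $w$ is the sum of the graphs of the $w_i$, with opposite orientations over $\Omega_+$ and $\Omega_-$. It has no boundary mod$(2Q)$ over the interior of the domain, and its mass is $\sum_i\int F[w_i]$.

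The word \emph{piecewise} refers to the closures of $\Omega_+$ and $\Omega_-$ separately. A point of $\Gamma$ is \emph{classical} if, near it, $\Gamma$ is a $C^{1,\alpha}$ hypersurface separating $\Omega_+$ from $\Omega_-$, $w$ is piecewise $C^{1,\alpha}$, and both one-sided gradients of $v$ are nonzero. We set
\[
H(x,r)=\fint_{B_r(x)}|v|^2,\qquad N(x,r)=\frac12\log_2\frac{H(x,r)}{H(x,r/2)}.
\]
An upper bound on the \emph{doubling index} $N(x,r)$ includes the requirement $H(x,r)>0$. Objects attached to a second map $w'$ carry a prime.

\subsection{Known results}
Minimizers are compact under convergence of the metric, and their mass measures converge with them \cite{DLHMS}. We need two further results.

\begin{theorem}\label{thm:graph}
Let $T$ be a $g$-minimizer whose tangent cone at $q$ is a plane of multiplicity $Q$. Take smooth coordinates centered at $q$ in which $g(q)$ is Euclidean and this plane is horizontal.
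\begin{enumerate}[(a)]
\item Given $\eps>0$, let $r$ be small, and let $(g',T')$ be a metric and a minimizer sufficiently close to $(g,T)$. In $\Cbf_r$, the current $T'$ is the graph of an $\eps$-Lipschitz map $w'$. Its sheets are regular off $\Gamma'$, and each point of $\Gamma'$ is classical or has a planar tangent cone of multiplicity $Q$.
\item We have $\sup_{B_r}|v|=O(r^{7/4})$. If $q$ is singular, then $\sup_{B_r}|v|\geq r^A$ for some $A$ and all small $r$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem A]{MW}. Since that theorem is stated in Euclidean space, we recall how the Riemannian version follows from results stated in manifolds, after an isometric embedding. The iteration in \cite[Section 3.1]{Decay} applies at every point of density at least $Q$. It shows that $T'$ stays close to a horizontal plane at all smaller scales, and that the tangent cone is a plane or an open book. In the second case the point is classical \cite[Theorem 3.2]{Odd}. In a ball containing no such point, $T'$ is an area-minimizing integral cycle \cite[Proposition 2.7]{DMS}. De Giorgi's theorem, applied in the largest such ball, gives regular sheets of small slope. There are exactly $Q$ of them, equally oriented, because $T'$ projects to $Q$ times the plane mod$(2Q)$ and its mass ratios are close to $Q$.

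The upper bound in (b) is \cite[Proposition 2.3]{Fine}. For the lower bound, \cite[Propositions 2.4, 2.7 and 2.8]{Fine} give a normal approximation over a center manifold which has bounded frequency at $q$ and nonzero, average-free blow-ups. By \cite[Theorem 17.24]{DLHMS}, it parametrizes $T$ over the ball of radius $r$ outside a set of measure $o(r^m)$. Hence some nearly vertical line in that ball meets $\spt T$ in two points whose distance is at least a fixed power of $r$.

\begin{theorem}[\cite{Lin}, {\cite[Sections 2 and 3]{Fine}}]\label{thm:linear}
Let $U\not\equiv0$ be a $\W$-valued Dir-minimizer on a ball. Then $U$ is locally Lipschitz and vanishes on no open set. Its frequency function is nondecreasing, and is constant only if $U$ is homogeneous. At each zero, $U$ has nonzero homogeneous blow-ups, and the frequency is a positive integer. The points of frequency at least $2$ form a closed set of dimension at most $m-2$. If $U$ is homogeneous, then the function $P$ equal to $\pm|U|$ on $\Omega_\pm$ is a harmonic polynomial.
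\end{theorem}

In the last case both $U$ and $|U|$ are harmonic off $\{P=0\}$. Hence
\[
U=Pe,\qquad\text{with $e\in W$ a unit vector, locally constant on $\{P\neq0\}$.}
\]
If $P$ is linear with $|\nabla P|=1$, we call $U$ a \emph{book}. Frequency monotonicity and the Cauchy--Schwarz inequality show that $\log H(x,r)$ is convex in $\log r$ for a Dir-minimizer. So $N(x,\cdot)$ is nondecreasing, and $N(x,r)=N(x,r/2)$ forces homogeneity about $x$.

We also use the following standard absorption lemma (cf. \cite{Si97}). Let $d\geq0$ be bounded, and suppose that
\begin{equation}\label{e:absorb}
\sup_{B_{r/5}(x)}d\leq\tau\sup_{B_r(x)}d+Mr^{-A}\qquad\text{whenever $B_r(x)\subset B_2$.}
\end{equation}
If $\tau\leq\tau(A)$, then $\sup_{B_1}d\leq C(A)M$.

\subsection{Reduction to a family of conformal metrics}
Fix a smooth metric $g_0$ and an integer $K\geq20$. Let $\psi_j$ be an orthonormal basis of eigenfunctions of its Laplacian. Put $f_j=c_0j^{-A_0}\psi_j$, with $A_0$ so large and $c_0>0$ so small that $\sum_j\|f_j\|_{C^K}<\frac14$. For $t\in[-2,2]^\N$ define
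\[
f_t=\sum_jt_jf_j,\qquad g_t=(1+f_t)^{2/m}g_0.
\]
Let $\mathbb P$ be the product of the uniform probability measures on $[-1,1]^\N$. Let $\Bscr$ be the set of $C^{20}$ metrics that have a minimizer with a flat singular point.

\begin{theorem}\label{thm:reduction}
\begin{enumerate}[(i)]
\item $\Bscr$ is a countable union of sets closed in $C^{20}$.
\item $\mathbb P\{t:g_t\in\Bscr\}=0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that one of the closed sets in (i) contains all smooth metrics conformal to some $g_0$ and close to it in some $C^K$. For $c_0$ small it then contains every $g_t$, contrary to (ii). So each of these sets has empty interior, both among smooth metrics and in each conformal class. Baire's theorem concludes the proof.
\end{proof}

The proof of Theorem \ref{thm:reduction} is completed in Section \ref{s:concl}.

\section{Doubling index and the critical radius}\label{s:doubling}

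\begin{definition}
Let $g$ be a metric on $B_{40}\times\,]-1,1[$ within $\eps$ of the Euclidean metric in $C^{20}$. We call $w$ an \emph{$\eps$-graph} if $|w|+|\nabla w|\leq\eps$ on $B_{40}$ and its graph is area-minimizing mod$(2Q)$ for $g$, with the structure in Theorem \ref{thm:graph}(a). We write $w\in\Cscr_k(\eps)$ if in addition $N(x,r)\leq k+\frac12$ for all $|x|\leq20$ and $r\leq20$.
\end{definition}

Unless stated otherwise, $c$ and $C$ depend only on $m,Q,k$, and $\eps$ is small in terms of these. We write $w_{x,r}=r^{-1}(w(x+r\,\cdot)-\eta(x)\one)$, with the correspondingly rescaled metric. If $w\in\Cscr_k(\eps)$, $|x|+20r\leq20$ and $|v(x)|\leq C\eps r$, then $w_{x,r}\in\Cscr_k(C\eps)$.

We record three consequences of minimality. First, off $\Gamma$ each difference $w_i-w_j$ solves a homogeneous linear equation in divergence form, with coefficients within $C\eps$ of those of the Laplacian. It has constant sign on each component, so it obeys the Harnack inequality.

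Second, if $\sum_i\tilde v_i=0$, the linear terms cancel in Taylor's formula, and
\begin{equation}\label{e:taylor}
\sum_iF[\eta+\tilde v_i]-QF[\eta]=\sum_i\int_0^1(1-s)\,D^2_{z,\xi}F[\eta+s\tilde v_i]\,(\tilde v_i,\nabla\tilde v_i)^{\otimes2}\,ds.
\end{equation}

Third, moving all the sheets together gives
\begin{equation}\label{e:mean}
\diverg F_\xi[\eta]-F_z[\eta]=\diverg E_1+E_0,\qquad |E_0|+|E_1|\leq C(|v|+|\nabla v|)^2.
\end{equation}
Modify $F$ for $|\xi|\geq1$ to make it uniformly convex in $\xi$. The \emph{replacement} of $\eta$ in a ball $B$ is the minimizer $h$ of the modified functional with the boundary values of $\eta$. Testing \eqref{e:mean} with $\eta-h$ gives
\begin{equation}\label{e:repl}
\int_B|\nabla(\eta-h)|^2\leq C\int_B(|v|+|\nabla v|)^4.
\end{equation}
By interior estimates, $h$ has small gradient in $\frac9{10}B$, and so solves the original equation there.

The next lemma, and the covering argument in Lemma \ref{lem:critical}, adapt familiar methods for critical sets of elliptic equations (cf. \cite{HHL,HJ}).

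\begin{lemma}\label{lem:compact}
\begin{enumerate}[(i)]
\item Let $w^j$ be $\eps_j$-graphs with $\eps_j\to0$, let $B_{r_j}(x_j)\subset B_{40}$, and let $\lambda_j>0$ satisfy $\lambda_j^2\geq H^j(x_j,r_j)$. Then a subsequence of $v^j(x_j+r_j\,\cdot)/\lambda_j$ converges to a Dir-minimizer, locally uniformly and in $W^{1,2}_{\rm loc}(B_1)$.
\item Let $\kappa>0$ not be an integer. For an $\eps$-graph with $\eps\leq\eps(m,Q,\kappa)$, the bound $N(x,r)\leq\kappa$ implies $N(x,r/2)\leq\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F_{\xi\xi}\leq(1+C\eps)I$ everywhere, and $F_{\xi\xi}\geq(1-C\eps)I$ for $|\xi|\leq2\eps$. Compare $w$ with $\eta\one+\tilde v$, where $\tilde v=v$ outside a ball $B$ and, after truncation, $|\tilde v|\leq\eps$. By \eqref{e:taylor},
\[
\int_B|\nabla v|^2\leq(1+C\eps)\int_B|\nabla\tilde v|^2+C\eps\int_B(|v|^2+|\tilde v|^2).
\]
This inequality is homogeneous in $v$, so the usual arguments for almost minimizers apply. Multiplying $v$ by a cutoff gives the Caccioppoli inequality. Geodesic interpolation on annuli gives strong convergence and minimality of the limit. Since the limits are Lipschitz, iteration gives a uniform Morrey decay, and hence equicontinuity. This proves (i).

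If (ii) failed, (i) would give a nonzero Dir-minimizer with $N(0,1)\leq\kappa\leq N(0,\frac12)$. It would be homogeneous of degree $\kappa$, contrary to Theorem \ref{thm:linear}.
\end{proof}

\begin{corollary}\label{cor:order}
Let $q\in\Ffrak(T)$, with coordinates as in Theorem \ref{thm:graph}. As $r\to0$, $N(0,r)$ tends to an integer $k\geq2$, and the maps $v(r\,\cdot)/H(0,r)^{1/2}$ subconverge to nonzero $k$-homogeneous Dir-minimizers. Given $\eps>0$, after a dilation, $T$ and all nearby minimizers for nearby metrics are graphs of maps in $\Cscr_k(\eps)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:graph}(b), $\liminf N(0,r)$ is finite. Lemma \ref{lem:compact}(ii) applies at small scales for every non-integer $\kappa$, so the limit exists. The blow-ups are therefore homogeneous, and their degree is an integer $k\geq\frac74$. For small $r$, we have $N(x,s)<k+\frac12$ when $s\in[r/2,r]$ and $|x|\ll r$. This persists for nearby minimizers, and Lemma \ref{lem:compact}(ii) extends it to all $s\leq r$.
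\end{proof}

We call $k$ the \emph{order} of $T$ at $q$. It equals $\lim_{r\to0}\log(\sup_{B_r}|w_Q-w_1|)/\log r$. This limit is the same in all nearly Euclidean coordinates in which $T$ is a graph of small slope.

\subsection{Regularity near a book}
Let $h$ be the replacement of $\eta$ in $B_{16}$, and let $u=(w-h\one)/\lambda$ with $0<\lambda\leq C\eps$. Up to terms fixed by the boundary values, the mass over $B_{14}$ equals $\lambda^2\sum_i\int G[u_i]$, where
\[
G(x,z,\xi)=\int_0^1(1-s)\,D^2_{z,\xi}F(x,h+s\lambda z,\nabla h+s\lambda\xi)\,(z,\xi)^{\otimes2}\,ds.
\]
On bounded sets, $G=\frac12|\xi|^2+O(\eps)$ in $C^{10}$, uniformly in $\lambda$.

We use the partial hodograph transform of \cite{KNS} (see also \cite{Kr}) in the following form. Let $u^0$ be a reference map, with interface $\Gamma^0$, that is piecewise $C^1$-close to a book with $P=x_m$. Call a Lipschitz pair $Z=(V,Y)$ with values in $\R^Q\times\R$ \emph{admissible} if $V_Q=V_1$ everywhere and $V\in\R\one$ on $\Gamma^0$. If $u$ is also piecewise $C^1$-close to the book, then $u_Q-u_1$ is strictly increasing in $x_m$. Hence
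\[
u(x+Y(x)e_m)=u^0(x)+V(x)
\]
for a unique admissible pair. Conversely, a small admissible variation of this pair defines a competitor, after reordering the sheets.

Let $\Ical(Z)$ denote $\sum_i\int G[u_i]$ in these variables, and put $b=\partial_mu^0$. When $G=\frac12|\xi|^2$, the chain rule gives
\begin{equation}\label{e:second}
\Ical''(0)[Z,Z]=\sum_i\int|\nabla V_i-b_i\nabla Y|^2+2\nabla u_i^0\cdot(\partial_mY\,\nabla V_i-\partial_mV_i\,\nabla Y).
\end{equation}
The first integrand controls $|\nabla Z|^2$, since $V_Q=V_1$ and $b_Q-b_1\geq c$. The second involves only the small derivatives $\partial_ju^0$ with $j<m$. So, also for our $G$, the integrand of $\Ical$ is uniformly convex in $\nabla Z$ near $Z=0$. After flattening and folding along $\Gamma^0$, the Euler--Lagrange system is strongly elliptic, with Dirichlet conditions for some components and natural conditions for the others.

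\begin{lemma}\label{lem:book}
For every $\tau>0$ there is $\delta>0$ with the following property. Let $w\in\Cscr_k(\delta)$, and suppose that $|v/\lambda-L|\leq2\delta$ on $B_{16}$ for a book $L$ and some $\lambda>0$. Then, in $B_8$, the set $\Gamma$ is a graph of $C^3$ norm at most $\tau$ over $\{L=0\}$, and on each side of it $u$ is $\tau$-close in $C^3$ to the corresponding linear piece of $L$.
\end{lemma}

\begin{proof}
Write $o(1)$ for quantities that tend to zero with $\delta$. By Lemma \ref{lem:compact}(ii), $N(y,r)\leq1+o(1)$ for all $y\in\Gamma\cap B_{12}$ and $r\leq4$. By Theorem \ref{thm:graph}(b), all these points are classical. For $r\leq\frac18$, let $u_{y,r}$ be formed from $w_{y,r}$ as $u$ is from $w$, with a suitable normalization. By Lemma \ref{lem:compact}(i), its average-free part is uniformly $o(1)$-close to a book. By \eqref{e:repl}, its average is $o(1)$ in $L^2$.

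Call $(y,r)$ \emph{good} if $u_{y,r}$ is piecewise $\tau_0$-close in $C^1$ to a book on $B_1$, where $\tau_0$ is a small fixed constant. In that case, take the book as reference map. The pair $Z$ is then a piecewise $C^1$ solution of the elliptic system above, with small norm. Difference quotients, followed by $L^q$ and Schauder estimates, bound $Z$ piecewise in $C^4$. The same bound follows for $u_{y,r}$ and its interface in $B_{1/2}$.

All pairs with $y\in\Gamma\cap\overline B_{10}$ and $r$ sufficiently small are good. Indeed, $w$ is piecewise $C^{1,\alpha}$, and the jump of $\nabla\eta$ is $O(|\nabla v|^2)$ by \eqref{e:mean}. So as $r\to0$ the maps $u_{y,r}$ become piecewise linear, up to an error $o(1)$ in $C^1$.

Now suppose that $(y',r)$ is good for all $y'\in\Gamma\cap B_{4r}(y)$. The normalizations on these balls are comparable. By \eqref{e:repl} and interior estimates, the normalized differences of their replacements are bounded in $C^4$. Using also interior estimates away from $\Gamma$, we find that $u_{y,2r}$ is piecewise bounded in $C^4$ on $B_{5/4}$. By interpolation, $(y,2r)$ is good.

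By induction, $(y,r)$ is good for all dyadic $r\leq\frac18$ and $y\in\Gamma\cap B_{10-8r}$. One more interpolation finishes the proof.
\end{proof}

Fix $\tau$ so small that the hodograph transform applies, and let $\delta_0$ be the resulting $\delta$. Call the ball $B_{16\rho}(x)$ \emph{simple} if either $v$ has no zero in its closure, or $|v(x+\rho\,\cdot)/\lambda-L|<\delta_0$ on $\overline B_{16}$ for a book $L$ and some $\lambda>0$.

\subsection{The critical radius}
Let $r_*(x)$ be the largest dyadic $r\leq1$ with $N(x,r)\leq\frac32$, and let $r_*(x)=0$ if there is none. By definition,
\begin{equation}\label{e:decay}
H(x,s)\leq C(s/r)^3H(x,r)\qquad\text{for }r_*(x)\leq s\leq r\leq20.
\end{equation}

\begin{lemma}\label{lem:critical}
Let $w\in\Cscr_k(\eps)$ and $|x|\leq18$.
\begin{enumerate}[(i)]
\item If $0<r\leq r_*(x)$, then $B_{16\rho}(x)$ is simple for some $\rho\in[cr,r/20]$.
\item We have $r_*(x)=0$ exactly when a flat singular point lies over $x$. This condition is closed under convergence of $(g,w,x)$ within the class.
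\item Let $\beta>0$ and $\eps\leq\eps(\beta)$. For $|x|\leq3$ and $r\leq R\leq6$, the $r$-neighborhood of $\{r_*<r\}$ meets $B_R(x)$ in a set of measure at most $C_\beta(r/R)^{2-\beta}R^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero Dir-minimizer with $N(0,1)\leq\frac32$ either does not vanish at $0$ or has a book as a blow-up there. So (i) follows by contradiction from Lemma \ref{lem:compact}.

If $r_*(x)>0$, then (i) and Lemma \ref{lem:book} show that all zeros near $x$ are classical, for $w$ and for all nearby maps. If $r_*(x)=0$, then $x$ is a non-classical zero by \eqref{e:decay}, and it is singular because $H>0$. This proves (ii).

For (iii), we claim that there is $\theta>0$ such that, when $R\leq1$, the set $\{r_*<\theta R\}\cap B_R(y)$ is covered by balls of radii $r_i\in[\theta R,R/2]$ with $\sum r_i^{m-2+\beta}\leq R^{m-2+\beta}$. If not, rescale counterexamples with $\theta,\eps\to0$. They converge to a Dir-minimizer $U$, which is nonzero by the doubling bound. Its points of frequency at least $2$ in $\overline B_1$ have a finite cover of the required kind. On the compact remainder, $N_U(\cdot,s)\leq\frac54$ for all small $s$, by monotonicity and continuity. This bounds $r_*$ from below there along the sequence, a contradiction. Now iterate the claim until all radii lie in $[r,r/\theta]$.
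\end{proof}

\begin{lemma}\label{lem:grad}
Let $w\in\Cscr_k(\eps)$, $B_r(x)\subset B_{18}$ and $\xi_0\in\R^m$. Put
\[
\Lambda^2=\fint_{B_r(x)}|\nabla\eta-\xi_0|^2+r^{-2}H(x,r)+\eps^2r^2.
\]
Then, almost everywhere in $B_{r/2}(x)$,
\[
|v|+r|\nabla v|\leq CH(x,r)^{1/2},\qquad|\nabla w_i-\xi_0|\leq C\Lambda.
\]
If $r\geq r_*(x)$ and $\xi_0$ is the mean of $\nabla\eta$ on $B_r(x)$, then $\Lambda\leq C\eps r^{1/2}$.
\end{lemma}

\begin{proof}
Almost every $y\in B_{r/2}(x)$ has $r_*(y)>0$. Choose a simple ball around $y$ with radius comparable to $s_0=\min\{r/4,r_*(y)\}$. Lemma \ref{lem:book}, or the linear equations for $w_i-w_j$, give $|\nabla v(y)|\leq CH(y,s_0)^{1/2}/s_0$. With \eqref{e:decay}, this proves the first estimate.

Let $O(s)$ be the mean square oscillation of $\nabla\eta$ on $B_s(y)$. For $s_0<s\leq r/4$, comparison with the replacement and \eqref{e:decay} give
\[
O(\theta s)\leq C\theta^2O(s)+C_\theta(s/r)\Lambda^2.
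\]
Hence $O(s)\leq C(s/r)\Lambda^2$. Summing over dyadic scales, $\fint_{B_{s_0}(y)}|\nabla w_i-\xi_0|^2\leq C\Lambda^2$. The estimates in the simple ball turn this into a pointwise bound. The last statement follows from \eqref{e:decay} and the same bound for $O$, started at unit scale with center $x$.
\end{proof}

In particular, if $0$ is a flat singular point with horizontal tangent plane, then
\begin{equation}\label{e:flatdecay}
\sup_{B_r}\big(r^{-1}|w|+|\nabla w|\big)\leq C\eps r^{1/2}\qquad\text{for all }r\leq40.
\end{equation}

\section{A mean value inequality for two minimizers}

For $w,w'\in\Cscr_k(\eps)$, with metrics $g$ and $g'$, put
\begin{equation}\label{e:sigma}
d^2=Q(\eta-\eta')^2+d_\W(v,v')^2,\qquad\sigma=\|\nabla(g-g')\|_\infty+\eps\|g-g'\|_\infty.
\end{equation}

\begin{proposition}\label{prop:mean}
There is $\eps_1=\eps_1(m,Q,k)>0$ such that, if $\eps\leq\eps_1$ and $B_r(x)\subset B_{10}$, then
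\[
\sup_{B_{r/2}(x)}d\leq C\fint_{B_r(x)}d+C\sigma.
\]
\end{proposition}

We first show that $d^2$ is almost subharmonic at the critical radius, and then sum the errors. Below, $\gamma>0$ is an exponent that depends only on $m$ and may decrease from line to line. We fix $\gamma_0=\frac1{16(m+1)}$.

\begin{lemma}\label{lem:local}
Let $w,w'\in\Cscr_k(\eps_0)$, with $\eps_0=\eps_0(m,Q,k)$ small. Let $0<D\leq\eps\leq\eps_0$, and define $\sigma$ by \eqref{e:sigma} with this $\eps$. Suppose that, for some $\xi_0$, we have on $B_{16}$
\begin{gather*}
|w_i-\xi_0\cdot x|+|\nabla w_i-\xi_0|\leq\eps,\qquad d+\sigma\leq D,\\
\|\nabla g\|_{C^{19}}+\|\nabla g'\|_{C^{19}}\leq\eps,\qquad\|g-g'\|_\infty\leq\eps^{1/2}.
\end{gather*}
Suppose also that $B_{16}$ is simple for $w$, or that $D\geq\eps^{\gamma_0}\sup_{B_{16}}|v|$. Put $a=F_{\xi\xi}(0,0,\xi_0)$. Then
\begin{align}
\int d^2\diverg(a\nabla\chi)&\geq-C(\eps^\gamma D+\sigma)D\|\chi\|_{C^2}\qquad\text{for }0\leq\chi\in C^2_c(B_1),\label{e:sub}\\
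\sup_{B_1}d&\leq C\Big(\eps+D^{-2}\int_{B_2}d^2\Big)^\gamma D.\label{e:sup}
\end{align}
\end{lemma}

\begin{proof}
After a linear change of variables close to the identity, we may assume that $a=I$. Let $M=D+\sup_{B_{16}}|v|\leq C\eps$ and $R=F-F'$. The Caccioppoli inequality for \eqref{e:mean} and Lemma \ref{lem:grad} give
\[
|\nabla v|+|\nabla v'|\leq CM,\qquad|\nabla w_i'-\xi_0|\leq C\eps\qquad\text{on }B_{12}.
\]
Subtract the two equations \eqref{e:mean}, and discard the constant vector $R_\xi(0,0,\xi_0)$ under the divergence. For $\zeta=\eta'-\eta$ this gives
\begin{equation}\label{e:zeta}
\Delta\zeta=\diverg E_1+E_0,\qquad|E_0|+|E_1|\leq C\big(\eps|\zeta|+\eps|\nabla\zeta|+\eps M+\sigma\big).
\end{equation}

\emph{Case 1: $D\geq\eps^{\gamma_0}\sup_{B_{16}}|v|$.} Here $M\leq2\eps^{-\gamma_0}D$, so \eqref{e:zeta} gives $\|\zeta\|_{W^{1,2m}(B_4)}\leq CD$. Testing with $\chi\zeta$ proves \eqref{e:sub} for $|\zeta|$, and interpolation proves \eqref{e:sup} for $|\zeta|$.

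It remains to treat $d_v=d_\W(v,v')$. Let $0\leq\chi\in C^1_c(B_2)$ with $\|\chi\|_{C^1}\leq1$, and let $v_s$ be the point at fraction $s$ of the geodesic from $v$ to $v'$. By \cite[Lemma 2.4.2]{KS},
\[
|\nabla v_{s\chi}|^2+|\nabla v_{1-s\chi}|^2\leq|\nabla v|^2+|\nabla v'|^2-s\nabla\chi\cdot\nabla d_v^2+Cs^2M^2.
\]
Compare $w$ with $\eta\one+v_{s\chi}$, and $w'$ with $\eta'\one+v_{1-s\chi}$. In each case \eqref{e:taylor} equals half the Dirichlet integrand, up to $O(\eps^{1/2}M^2)$. With $s=\eps^{1/4}$ we obtain
\[
\int\nabla\chi\cdot\nabla d_v^2\leq C\eps^{1/4}M^2.
\]
This proves \eqref{e:sub}. Next, test with the potential of the difference of two radial mollifiers, at scales $\tau$ and $\frac12$. Since $d_v^2$ is $CM^2$-Lipschitz,
\[
\sup_{B_1}d_v^2\leq C\int_{B_2}d_v^2+C(\tau+\tau^{-m}\eps^{1/4})M^2.
\]
The choice $\tau=\eps^{4\gamma_0}$ proves \eqref{e:sup}.

\emph{Case 2: $D<\eps^{\gamma_0}\sup_{B_{16}}|v|$ and $v$ has no zeros.} By the Harnack inequality and the doubling bound, $v$ and $v'$ lie in the same cone on $B_8$. So $d=|w-w'|$ there. Each $w_i'-w_i$ satisfies \eqref{e:zeta} without the term $\eps M$, and we argue as for $\zeta$.

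\emph{Case 3: $D<\eps^{\gamma_0}\sup_{B_{16}}|v|$ and $v/\lambda$ is close to a book.} Put $\delta=D/\lambda$, and note that $\lambda\leq C\eps$. Let
\[
u=(w-h\one)/\lambda,\qquad u'=(w'-h\one)/\lambda.
\]
Our hypotheses give $G=\frac12|\xi|^2+O(\eps)$. Lemma \ref{lem:book} applies to both $w$ and $w'$. Thus $u$ is piecewise bounded in $C^3$, and $|\nabla^2w'|\leq C\eps$ piecewise. The difference $h'-h$ is $O(\lambda)$ and solves a linear equation with right-hand side $O(\sigma)$. So $u'$ is piecewise bounded in $C^{1,1/2}$.

Describe $u'$ by an admissible pair $Z=(V,Y)$ over the reference map $u$. Then $|Z|$ is pointwise comparable to $d/\lambda$, and interpolation gives $|\nabla Z|\leq C\delta^{1/3}$. Let $\Psi=(\dot V,\dot Y)$ be admissible with compact support, and write $\Psi^\flat=\dot V-b\dot Y$. From here on, gradients are taken piecewise.

\emph{First variation.} We have $\Ical'(0)=0$, and we claim that
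\begin{equation}\label{e:first}
\lambda|\Ical'(Z)\Psi|\leq C\|\nabla(g-g')\|_\infty\|\Psi\|_{L^1}+C\eps\|g-g'\|_\infty\|\Psi\|_{W^{1,1}}.
\end{equation}
Since $w'$ is stationary for $F'$, the quantity $\lambda^2\Ical'(Z)\Psi$ is the first variation of $\sum_i\int R[w_i']$. Put $\psi=\dot V-\dot Y\partial_mu'$, and integrate by parts on each side of $\Gamma'$. The interior integrand is
\[
\lambda\sum_i(R_z-\diverg R_\xi)\psi_i=O(\lambda\sigma|\Psi|).
\]
On $\Gamma'$, with unit normal $n$, we get the jump of $\sum_i(\lambda\psi_iR_\xi\cdot n+\dot Yn_mR)$. Expand $R$ about the slope $\nabla h+\lambda\nabla_{\Gamma'}u_i'$, which is the same for all sheets on both sides. The terms linear in $\lambda\partial_nu_i'$ cancel, so the jump is $O(\lambda^2\|g-g'\|_\infty|\Psi|)$. This proves \eqref{e:first}.

Now $\Ical'(Z)=\int_0^1\Ical''(sZ)[Z,\cdot]\,ds$ is a linear, strongly elliptic system for $Z$ with piecewise H\"older coefficients. Hence
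\begin{equation}\label{e:Z}
\|Z\|_{W^{1,2m}(B_4)}\leq C\delta,
\end{equation}
and \eqref{e:sup} follows by interpolation.

\emph{Second variation.} We claim that
\begin{equation}\label{e:hess}
\Ical''(0)[\Psi,\Psi]=\int|\nabla\Psi^\flat|^2+O(\eps^\gamma)\|\Psi\|^2_{W^{1,2}}.
\end{equation}
The equations for $u$ give $\Delta u=O(\eps)$ piecewise in $C^1$. The natural boundary condition says that $\sum_i(G-\partial_nu_i\,G_\xi\cdot n)$ is continuous across $\Gamma$. So the jump of $|\partial_nu|^2$ is $O(\eps)$ in $C^1(\Gamma)$. By \eqref{e:repl} and interpolation, the average of $u$ is $O(\eps^\gamma)$ piecewise in $C^2$.

We may use \eqref{e:second}, which splits into an average part and an average-free part. The average part has the required form by the last remark. So assume that $u$ and $\dot V$ are average-free; both then vanish on $\Gamma$. Integrating by parts in the second term, \eqref{e:second} becomes
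\[
\int|\nabla\Psi^\flat|^2+\nabla b\cdot\nabla(2\dot Y\dot V-\dot Y^2b)-2\,\partial_m\dot Y\,\dot V\cdot\Delta u.
\]
Integrate the middle term by parts, using $\Delta b=O(\eps)$. What remains is the integral over $\Gamma$ of $\dot Y^2$ times the jump of $b\cdot\partial_nb$. Since $u=0$ on $\Gamma$, on either side we have
\[
b\cdot\partial_nb=-n_m^2(\diverg_\Gamma n)|\partial_nu|^2+\tfrac12n_m\,e_m\cdot\nabla_\Gamma|\partial_nu|^2+O(\eps).
\]
The jump is therefore $O(\eps^\gamma)$, and the trace inequality proves \eqref{e:hess}.

\emph{Conclusion.} Put $\vphi=\lambda Z^\flat$. Polarize \eqref{e:hess} and combine it with \eqref{e:first} and \eqref{e:Z}. For $\Psi$ supported in $B_3$ we obtain
\begin{equation}\label{e:jacobi}
\Big|\int\nabla\vphi\cdot\nabla\Psi^\flat\Big|\leq C\|\nabla(g-g')\|_\infty\|\Psi\|_{L^1}+C\big((\eps+\delta)^\gamma D+\eps\|g-g'\|_\infty\big)\|\Psi\|_{W^{1,2}}.
\end{equation}
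Up to this point we have used only that $\delta$ is small.

Take $\Psi=\chi Z$ and use $\delta\leq C\eps^{\gamma_0}$. This gives $\int\nabla|\vphi|^2\cdot\nabla\chi\leq C(\eps^\gamma D+\sigma)D\|\chi\|_{C^1}$. The jump of $|\vphi|^2$ across $\Gamma$ is $O(\eps^\gamma D^2)$, because $V\in\R\one$ there and the jumps of $|b|^2$ and $b\cdot\one$ are $O(\eps^\gamma)$. Also $d=|\vphi|+O(\delta^{1/3}D)$ outside a strip of measure $O(\delta)$ around $\Gamma$. Integrating by parts, we obtain \eqref{e:sub}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Let $D=\sup_{B_5}d+\sigma\leq C\eps$, which we may assume positive. We first prove that
\begin{equation}\label{e:unit}
\sup_{B_1}d\leq C\kappa^\gamma D,\qquad\text{where }\kappa=\eps+D^{-1}\Big(\sigma+\int_{B_5}d\Big).
\end{equation}

Put $r_0=\min\{1,(D/\eps)^{2/3}\}$ and
\[
\tilde r(x)=\inf_{y\in B_6}\big(\max\{r_*(y),r_0\}+|x-y|\big).
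\]
This function is $1$-Lipschitz and takes values in $[r_0,1]$. At each point, either $\tilde r\leq r_*$ or $\tilde r=r_0$. Take a finite Whitney cover of $\overline B_3$ by balls $B_{c\tilde r(x_l)}(x_l)$, with a partition of unity $\vartheta_l$. If $\tilde r(x_l)\leq r_*(x_l)$, let $\rho_l$ be given by Lemma \ref{lem:critical}(i) with $r=\tilde r(x_l)$. Otherwise let $\rho_l=r_0/20$.

By Lemma \ref{lem:grad} there are slopes $\xi_l$ with
\[
\rho_l^{-1}|v|+|\nabla w_i-\xi_l|\leq C\eps\rho_l^{1/2}\qquad\text{on }B_{16\rho_l}(x_l).
\]
Rescale both graphs by $\rho_l$ about $(x_l,\eta(x_l))$. Lemma \ref{lem:local} then applies with
\[
\eps_l=C\eps\rho_l^{1/2},\qquad D_l=CD/\rho_l,\qquad\sigma_l\leq C\rho_l^{1/2}\sigma.
\]
Indeed, $D\leq C\eps\rho_l^{3/2}$, and so $\|g-g'\|_\infty\leq\min\{2\eps,C\rho_l^{3/2}\}\leq\eps_l^{1/2}$. Moreover, if $\tilde r(x_l)=r_0$, then $|v|\leq C\eps r_0^{3/2}\leq CD$ on the ball.

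Let $a_l$ be the corresponding matrices. Put $a=\sum\vartheta_la_l$ and $\mathcal L=\diverg(a\nabla\,\cdot)$. Then $|a-a_l|\leq C\eps\tilde r^{1/2}$ on $\spt\vartheta_l$, and $|\nabla^ja|\leq C\tilde r^{1/2-j}$ for $j=1,2$. Sum \eqref{e:sub} over the functions $\vartheta_l\chi$. For $0\leq\chi\in C^2_c(B_3)$ this gives
\begin{equation}\label{e:global}
\int d^2\mathcal L\chi\geq-C\kappa^\gamma D^2\sum_l\rho_l^{m-2+\gamma}\sup_{\spt\vartheta_l}\sum_{j=0}^2\rho_l^j|\nabla^j\chi|.
\end{equation}
With this $\gamma$, fix $\beta=\gamma/2$.

Consider a ball of the cover that meets $B_1$, and give it the index $0$. Let $\omega\geq0$ be a standard bump function, equal to $\rho_0^{-m}$ on $B_{2\rho_0}(x_0)$ and supported in $B_{3\rho_0}(x_0)$. Let $\chi_0$ solve $-\mathcal L\chi_0=\omega$ in $B_3$ with zero boundary values. The Green function bound and Schauder estimates at scale $\tilde r$ give
\[
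\sum_{j=0}^2\tilde r^j|\nabla^j\chi_0|\leq C(|x-x_0|+\rho_0)^{2-m-\beta}\qquad\text{on }B_{11/4}.
\]
By Lemma \ref{lem:critical}(iii), $\int_{B_R(x_0)\cap B_3}\tilde r^{\gamma-2}\leq CR^{m-2+\gamma}$, and $\nabla a$ is bounded in $L^2$.

Let $\chi$ be $\chi_0$ times a cutoff equal to $1$ on $B_2$ and supported in $B_{5/2}$. Summing over dyadic annuli about $x_0$ shows that the sum in \eqref{e:global} is at most $C$. Also $\mathcal L\chi+\omega$ is bounded in $L^2$. Therefore
\[
\int\omega d^2\leq C\|d^2\|_{L^2(B_3)}+C\kappa^\gamma D^2\leq C\kappa^\gamma D^2.
\]
Now \eqref{e:sup} gives \eqref{e:unit}.

By Young's inequality, \eqref{e:unit} implies that for every $\tau>0$,
\[
\sup_{B_s(y)}d\leq(\tau+C\eps^\gamma)\sup_{B_{5s}(y)}d+C_\tau\Big(\fint_{B_{5s}(y)}d+\sigma\Big)
\]
when $y=0$ and $s=1$. We claim the same bound for all $|y|\leq10$ and $s\leq\frac14$. If $d(y)\geq C\eps s$, it follows from the Lipschitz bound. If neither $v$ nor $v'$ vanishes in $B_{5s}(y)$, it follows from the linear equations for $w_i'-w_i$. In the remaining case, the common rescalings of $w$ and $w'$ lie in $\Cscr_k(C\eps)$, and \eqref{e:unit} applies to them. The absorption lemma \eqref{e:absorb} with $A=m$, and a covering, finish the proof.
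\end{proof}

\section{Persistence of slow decay}

Write $D(r)=\sup_{B_r}d$. The main result of this section is a three-annulus statement, in the spirit of \cite{Si83}, for two minimizers of the same order.

\begin{proposition}\label{prop:persist}
Let $k\geq2$. For every sufficiently small $\theta>0$ there is $\delta>0$ with the following property. Let $w,w'\in\Cscr_k(\eps)$ with $\eps\leq\delta$. Suppose that $\sigma\leq\delta D(1)$, and that
\begin{equation}\label{e:pinch}
|N(0,r)-k|\leq\delta,\qquad|N'(0,r)-k|\leq\delta\qquad\text{for all }r\leq20.
\end{equation}
If $D(\theta)\geq\theta^{5/4}D(1)$, then $D(\theta^2)\geq\theta^{5/4}D(\theta)$.
\end{proposition}

We first describe limits of differences that are much smaller than the separation of the sheets.

\begin{lemma}\label{lem:limit}
Let $w^j,w'^j\in\Cscr_k(\eps_j)$ with $\eps_j\to0$. Suppose that $v^j/\lambda_j\to Pe$ locally uniformly in $B_1$, where $P\not\equiv0$ is homogeneous of degree $k$. Let $D_j\geq\sup_{B_1}d^j$ be positive numbers with
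\[
\frac{D_j}{\lambda_j}\to0,\qquad\frac{\eps_j\|g^j-g'^j\|_\infty}{D_j}\to0,\qquad\frac{\|\nabla(g^j-g'^j)\|_\infty}{D_j}\to\bar\sigma<\infty.
\]
Then a subsequence of $(w'^j-w^j)/D_j$ converges locally uniformly in $B_1\setminus\{P=0\}$. Write the limit as
\[
\vphi=\zeta_1\one+\zeta_2e+\vphi^\perp,\qquad\text{with $\vphi^\perp$ orthogonal to $\one$ and $e$.}
\]
Then $|\Delta\zeta_1|+|\Delta\zeta_2|\leq C\bar\sigma$ as distributions in $B_1$. If $\bar\sigma=0$, then $|\vphi^\perp|$ is subharmonic in $B_1$ and $|\vphi^\perp|\leq C|x|^k$.
\end{lemma}

\begin{proof}
Off $\{P=0\}$, the convergence and the bound $|\Delta\vphi|\leq C\bar\sigma$ follow from the equations for the sheets.

Near a zero of $P$ with $\nabla P\neq0$, a fixed small ball is simple for all large $j$. So \eqref{e:Z} and \eqref{e:jacobi} apply there, and their error terms vanish in the limit. By \eqref{e:Z}, the traces of $\vphi$ on $\{P=0\}$ have the form $V-Y\partial_mP\,e$, where $V\in\R\one$ and $Y$ are the same on both sides. Thus $\zeta_1$ and $\zeta_2$ are continuous across $\{P=0\}$, and $\vphi^\perp$ vanishes there.

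Every piecewise Lipschitz field with traces of the form $V-Yb$ equals $\Psi^\flat$ for an admissible $\Psi$. So we may test \eqref{e:jacobi} with $\Psi^\flat=\chi\one$, and with $\Psi^\flat=\chi b/\partial_mP$, which converges to a constant multiple of $\chi e$. This bounds $\Delta\zeta_1$ and $\Delta\zeta_2$ near the zero.

The remaining set $\{P=|\nabla P|=0\}$ is algebraic of dimension at most $m-2$. It has zero capacity, so it is removable for bounded solutions and subsolutions.

Finally let $\bar\sigma=0$. The bounded subharmonic function $|\vphi^\perp|$ vanishes on $\{P=0\}$. The first Dirichlet eigenvalue of $\{P\neq0\}\cap\partial B_1$ is $k(k+m-2)$. So the $L^2$ mean $y(r)$ of $|\vphi^\perp|$ on $\partial B_r$ satisfies Carleman's inequality
\[
r^2y''+(m-1)ry'\geq k(k+m-2)y.
\]
Since $y\leq1$, this gives $y\leq r^k$. Subharmonicity gives the pointwise bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:persist}]
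Fix $\theta$ and take counterexamples with $\delta_j\to0$. Put $D_j=D^j(1)$ and $\lambda_j=H^j(0,1)^{1/2}$. We claim that, along a subsequence, $d^j/D_j$ converges almost everywhere to a function $d_\infty$ with
\begin{equation}\label{e:affine}
\big|d_\infty-|\ell|\big|\leq C|x|^2\qquad\text{on }B_{1/2},
\end{equation}
for some affine map $\ell:\R^m\to\R^2$.

If $D_j/\lambda_j\to0$, this follows from \eqref{e:pinch} and Lemma \ref{lem:limit} with $\bar\sigma=0$. Otherwise we may assume that $\lambda_j/D_j$ is bounded. By Lemma \ref{lem:compact} and \eqref{e:pinch}, both $v^j/D_j$ and $v'^j/D_j$ converge to $k$-homogeneous maps, possibly zero. Their distance is then $k$-homogeneous, hence at most $|x|^k$. By \eqref{e:zeta}, $(\eta'^j-\eta^j)/D_j$ converges to a bounded harmonic function. This proves \eqref{e:affine}.

Let $A=\sup_{B_\theta}|\ell|$. Proposition \ref{prop:mean} and \eqref{e:affine} give
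\[
\theta^{5/4}\leq\limsup_j\frac{D^j(\theta)}{D_j}\leq C(A+\theta^2),\qquad\liminf_j\frac{D^j(\theta^2)}{D_j}\geq c\theta A-C\theta^4.
\]
For small $\theta$, it follows that $D^j(\theta^2)\geq c\theta D^j(\theta)\geq\theta^{5/4}D^j(\theta)$ for large $j$. This is a contradiction.
\end{proof}

\section{Variations of the metric}\label{s:metric}

We return to the family $g_t$. For a current $T$, let $\mu$ be its mass measure with respect to $g_0$. Regard $\R^n$ as the set of sequences supported in the first $n$ coordinates, and let $X$ be the span of the $f_j$.

\begin{lemma}\label{lem:alex}
There is an integer $J$ such that the following holds for $\mathbb P$-almost every $t$. There is a bounded symmetric bilinear form $\bfrak$ on $H^J(\Sigma)$ such that, for every $n$,
\[
\|\mu'-\mu-\bfrak(f_s,\cdot)\|_{H^{-J}}=o(|s|)\qquad\text{as $s\to0$ in $\R^n$.}
\]
Here $T$ is any $g_t$-minimizer and $T'$ is any $g_{t+s}$-minimizer.
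\end{lemma}

\begin{proof}
The $g_t$-mass of a current is $\int(1+f_t)\,d\mu$, which is affine in $t$. So the least mass $\mathcal E(t)$ is concave, and $(\mu(f_j))_j$ is a supergradient whenever $T$ is a minimizer.

By Alexandrov's theorem and Fubini's theorem, at almost every $t$ the restriction of $\mathcal E$ to each $t+\R^n$ is twice differentiable. Its supergradient is then differentiable at $t$. This defines a symmetric, negative semidefinite form $\bfrak$ on $X$ with
\[
(\mu'-\mu)(f_j)=\bfrak(f_s,f_j)+o(|s|)\qquad\text{for each }j.
\]

We need a bound that is uniform in $j$. On each slice parallel to $\R^n+\R e_j$, the Hessian of $\mathcal E$ is a measure of mass at most $C(n)$. The oscillation of the supergradient on a ball of radius $r$ is at most $Cr$ times the mean of $|D^2\mathcal E|$ on the double ball; see \cite[Section 6.3]{EG}. The weak type estimate for the maximal function therefore gives
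\[
|(\mu'-\mu)(f_j)|\leq j^2|s|\qquad\text{for all $s\in\R^n$ with $|s|\leq\tfrac14$,}
\]
outside a set of $t$ of probability at most $C(n)j^{-2}$. The same argument gives $|\bfrak(f_j,f_j)|\leq j^2$ outside such a set.

By the Borel--Cantelli lemma, for almost every $t$ and each $n$, these bounds hold for all large $j$. Since $\bfrak$ is semidefinite, $|\bfrak(\psi_i,\psi_j)|\leq C(ij)^{A_0+1}$. Weyl's law and dominated convergence give the lemma, with $J$ depending only on $m$ and $A_0$.
\end{proof}

We may assume that $H^J\subset C^{20}$. Next we convert this weak control into a uniform bound. A multiple sheet that splits changes $\mu$ only to second order, so splitting must be excluded. It is enough to do this at finitely many points.

\begin{proposition}\label{prop:strong}
Let $w\in\Cscr_k(\eps_1)$ describe $T$ in a smooth chart, with $v(0)=0$. There are finitely many points $y_l\in B_4\setminus\Gamma$ such that every component of $B_4\setminus\Gamma$ that meets $B_2$ contains one of them, and the following holds. Let $w'\in\Cscr_k(\eps_1)$ describe $T'$. Suppose that $w'$ is sufficiently close to $w$ in $C^0$, and that
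\begin{equation}\label{e:nosplit}
w_i(y_l)=w_j(y_l)\quad\Longrightarrow\quad w'_i(y_l)=w'_j(y_l).
\end{equation}
Then
\[
\sup_{B_1}d\leq C\varsigma,\qquad\text{where }\varsigma=\|\mu'-\mu\|_{H^{-J}}+\|g'-g\|_{C^1}.
\]
Here and in the proof, constants may depend on $w$, $J$ and the chart.
\end{proposition}

\begin{proof}
Put $\varrho=\min\{1,\dist(\cdot,\Gamma)\}$ and $\phi=|w_Q-w_1|$. The letter $A$ denotes large exponents, which may increase from line to line.

\emph{Step 1: chains.} We use Caffarelli's chain argument \cite{Ca}; see \cite{CLMM} for a related bound on nodal domains. The Harnack inequality, the doubling bound and Lemma \ref{lem:grad} give, for $y\in B_3\setminus\Gamma$,
\[
c\varrho(y)^{k+1}\leq\phi(y)\leq C\varrho(y),\qquad|\nabla\phi|\leq C\phi(y)/\varrho(y)\quad\text{on }B_{2\varrho(y)}(y).
\]
The constant in the gradient bound depends only on $m,Q,k$.

If $\varrho(y)<1$, there is $y'\in\overline B_{\varrho(y)}(y)$ with $\phi(y')\geq(1+c)\phi(y)$, provided $\eps_1$ is small. Otherwise a limit of normalizations of $\phi$ would be a Lipschitz harmonic function on a ball, with a positive maximum at the center and a zero on the boundary. By the gradient bound, the segment $[y,y']$ stays at distance at least $c\varrho(y)$ from $\Gamma$.

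Start at $y\in B_2\setminus\Gamma$ and repeat this step until $\varrho\geq\varrho_0$. Since $\phi$ grows geometrically, there are at most $C(1+|\log\varrho(y)|)$ steps, of total length at most $C\varrho_0^{1/(k+1)}$. Fix $\varrho_0$ so that this length is less than $1$. Cover the compact set $\{\varrho\geq\varrho_0\}\cap\overline B_3$ by finitely many balls $B_{\varrho_0/2}(y_l)$ centered in it.

We have joined $y$ to some $y_l$ by a chain on which $\phi\geq c\phi(y)$. By the Harnack inequality along the chain, each $|w_i-w_j|$ either vanishes on the component of $y$, or is at least $c\varrho(y)^A$ at $y$.

\emph{Step 2: an estimate away from $\Gamma$.} Let $s\leq c\varrho(y)^A$, so that distinct sheets of $w$ are at least $10s$ apart over $B_s(y)$. We claim that, for all $\tau\in\,]0,\frac12[$,
\begin{equation}\label{e:pointwise}
d(y)\leq C\tau\sup_{B_s(y)}d+C(\tau s)^{-A}\varsigma.
\end{equation}
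This is trivial unless $\varsigma\leq s^A$, which we now assume.

Test $\mu'-\mu$ with bump functions and use the lower density bound. This shows that the two supports over $B_4$ are within distance $s^2$ of each other. So $v'$ has no zero along the chain from $y$. Hence $v'$ lies in the same cone as $v$ near $y$. By \eqref{e:nosplit} and the Harnack inequality, sheets that coincide for $w$ near $y$ also coincide for $w'$. As the sheets are ordered, it follows that $|w_i'-w_i|\leq Cs^2$ on $B_s(y)$.

Let $\chi$ be a bump function on $B_{\tau s}(y)$. Test $\mu'-\mu$ with $\chi(x)(z-w_i(y))$, cut off at vertical distance $2s$ from the $i$-th sheet. If $F_0$ is the area integrand of $g_0$, we get
\[
\Big|\int\chi\Big((w_i'-w_i)F_0[w_i']+(w_i-w_i(y))(F_0[w_i']-F_0[w_i])\Big)\Big|\leq C(\tau s)^{-A}\varsigma.
\]
Interior estimates give $s|\nabla(w_i'-w_i)|\leq C(\sup_{B_s(y)}d+\varsigma)$ on $B_{s/2}(y)$. Also $|w_i-w_i(y)|\leq\tau s$ on $\spt\chi$. These bounds imply \eqref{e:pointwise}.

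\emph{Step 3: absorption.} By Lemma \ref{lem:grad} and the doubling bound, every ball contains a ball of comparable radius that misses $\Gamma$. This porosity implies
\[
|B_r(x)\cap\{\varrho<\tau r\}|\leq C\tau^cr^m.
\]
Let $B_r(x)\subset B_2$, and use \eqref{e:pointwise} with $s=c(\tau r)^A$ on the rest of $B_{r/2}(x)$. Proposition \ref{prop:mean} gives
\[
\sup_{B_{r/4}(x)}d\leq C\tau^c\sup_{B_r(x)}d+C_\tau r^{-A}\varsigma.
\]
Since $A$ does not depend on $\tau$, the absorption lemma \eqref{e:absorb} applies.
\end{proof}

\section{Jacobi fields, Runge approximation and genericity}\label{s:concl}

Consider the space of triples $(g,T,q)$, where $g$ is a $C^{20}$ metric, $T$ is a $g$-minimizer taken mod$(p)$, and $q\in\Sigma$. It is separable and metrizable, and its projection to the space of metrics is proper. By Corollary \ref{cor:order} and Lemma \ref{lem:critical}(ii), the triples with $q\in\Ffrak(T)$ form a locally closed subset. This subset is a countable union of closed sets, and their projections are closed. This proves Theorem \ref{thm:reduction}(i).

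For the rest of the paper we assume that Theorem \ref{thm:reduction}(ii) fails.

\subsection{Choice of a metric}
The order and the tangent plane at a flat singular point are locally pointwise limits of continuous functions of the triple, so they are Borel. By measurable selection and Lusin's theorem, there is a compact set $E$ with $\mathbb P(E)>0$ and the following property. For $t\in E$ we have a $g_t$-minimizer $T(t)$ and a point $q(t)\in\Ffrak(T(t))$ of fixed order $k$, with tangent plane $\pi(t)$, all depending continuously on $t$. We regard $\pi(t)$ as a point of the bundle of tangent hyperplanes of $\Sigma$, which has dimension $2m+1$. In particular it determines $q(t)$.

Fix a countable base of closed balls in $\Sigma$. For each such ball and each $i\leq Q$, consider the set of $t\in E$ for which $T(t)$ has a point of density at least $i$ in the ball. These sets are closed. Let $\mathscr E$ be the countable family of their finite intersections.

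\begin{lemma}\label{lem:choice}
There is $t\in E$ for which Lemma \ref{lem:alex} holds and which has the following properties, for every $E'\in\mathscr E$ containing $t$ and every $n$.
\begin{enumerate}[(i)]
\item The origin is a density point of $\{s\in\R^n:t+s\in E'\}$.
\item Every rational subspace $\mathcal V\subset\R^n$ of dimension $2m+2$ contains nonzero vectors $s_\nu\to0$ with $t+s_\nu\in E'$ and $\dist(\pi(t+s_\nu),\pi(t))=o(|s_\nu|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (i) holds almost everywhere, by the theorems of Lebesgue and Fubini.

If (ii) fails at $t$ for some $E'$ and $\mathcal V$, then there is $l\in\N$ such that
\[
|s|\leq l\dist(\pi(t+s),\pi(t))\qquad\text{whenever $s\in\mathcal V$, $|s|\leq1/l$ and $t+s\in E'$.}
\]
The set of such $t$ is Borel. Its intersection with a translate of $\mathcal V$ is locally a Lipschitz image of a subset of a $(2m+1)$-dimensional manifold, so it has measure zero. By Fubini's theorem the set is $\mathbb P$-null. There are countably many choices of $E'$, $\mathcal V$ and $l$.
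\end{proof}

Fix this $t$, and write $g=g_t$ and $T=T(t)$. Use the coordinates of Corollary \ref{cor:order} at $q(t)$, dilated so that $T(t')$ is the graph of a map $w(t')\in\Cscr_k(\eps_1)$ for all $t'\in E$ near $t$. Then $w(t')\to w=w(t)$ uniformly as $t'\to t$.

Choose a small ball of the base around each point $(y_l,w_i(y_l))$ of Proposition \ref{prop:strong}, and prescribe in it the multiplicity of that sheet. This defines a set $E'\in\mathscr E$ containing $t$. Sheets that touch off $\Gamma'$ coincide locally. So \eqref{e:nosplit} holds for all $t'\in E'$ near $t$.

\subsection{Jacobi fields}
Call a map $B_1\setminus\Gamma\to\R^Q$ \emph{sheetwise} if its $i$-th and $j$-th components agree wherever $w_i=w_j$. For $f\in C^1(\Sigma)$ put $\hat f=f/(1+f_t)$ and
\[
S[f]_i=F[w_i]\,\partial_z\hat f(x,w_i)-F_\xi[w_i]\cdot\nabla\big(\hat f(x,w_i(x))\big).
\]
Every continuous sheetwise map $S$ with compact support in $B_1\setminus\Gamma$ is a uniform limit of maps $S[f]$. Here $f$ can be taken smooth, supported over a small neighborhood of $\spt S$, uniformly small, and with $|\nabla f|\leq C\sup|S|$. To see this, smooth $S$, set $\hat f=(z-w_i)S_i/F[w_i]$ near each sheet, cut off in a thin layer, and mollify $f$.

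Let $f=f_s\in X$. By Lemma \ref{lem:choice}(i) there are $\tau_\nu\downarrow0$ and $s_\nu\to s$ in some $\R^n$ with $t+\tau_\nu s_\nu\in E'$. For any such sequence, the quotients
\begin{equation}\label{e:quotient}
\frac{w(t+\tau_\nu s_\nu)-w}{\tau_\nu}
\end{equation}
are bounded on $B_1$, by Lemma \ref{lem:alex} and Proposition \ref{prop:strong}. By interior estimates, a subsequence converges in $C^1_{\rm loc}(B_1\setminus\Gamma)$ to a sheetwise map $\vphi_f$. It satisfies
\begin{equation}\label{e:response}
\mathcal J_i(\vphi_f)_i=S[f]_i\quad\text{off }\Gamma,\qquad\sup_{B_1}|\vphi_f|\leq C\big(\|\bfrak(f,\cdot)\|_{H^{-J}}+\|f\|_{C^1}\big),
\end{equation}
where $\mathcal J_i$ is the linearization of $\diverg F_\xi-F_z$ at $w_i$.

Let $f'$ be smooth and supported in $(B_1\setminus\Gamma)\times\,]-1,1[$. Differentiate $\mu(f')=\sum_i\int\hat f'F[w_i]$, and integrate by parts using the equation for $w_i$. After absorbing the dilation factor into $\bfrak$, we get
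\begin{equation}\label{e:green}
\bfrak(f,f')=\int\vphi_f\cdot S[f'].
\end{equation}
This identity determines $\vphi_f$. So the whole sequence \eqref{e:quotient} converges, and $f\mapsto\vphi_f$ is linear. By \eqref{e:response} it extends continuously to $H^J(\Sigma)$, and \eqref{e:response} and \eqref{e:green} remain valid.

Fix radii $r_j\to0$ such that $v(r_j\,\cdot)/H(0,r_j)^{1/2}\to Pe$, and let
\[
\mathcal P=\{\ell_1\one+\ell_2e:\ \ell_1,\ell_2\text{ affine functions on }\R^m\}.
\]
This space has dimension $2m+2$. The next proof follows the duality method of Lax \cite{Lax}, with the symmetry of $\bfrak$ in place of Green's identity.

\begin{proposition}\label{prop:runge}
For every $\Phi\in\mathcal P$ there are $f^j\in C^\infty(\Sigma)$, vanishing on $\Cbf_{50r_j}$, such that $\vphi_{f^j}(r_j\,\cdot)\to\Phi$ in $L^1(B_2)$.
\end{proposition}

\begin{proof}
Suppose not. By the Hahn--Banach theorem, along a subsequence there are maps $S^j:B_2\to\R^Q$ and a number $\tau>0$ with
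\begin{equation}\label{e:HB}
|S^j|\leq1,\qquad\int S^j\cdot\Phi\geq2\tau,\qquad\int S^j\cdot\vphi_{f'}(r_j\,\cdot)=0
\end{equation}
for all smooth $f'$ that vanish on $\Cbf_{50r_j}$. Average $S^j$ over the coinciding sheets of $w(r_j\,\cdot)$. This preserves the first and third properties. It changes the middle integral by $o(1)$, since sheets with different components of $e$ are eventually distinct. So we may assume that $S^j$ is sheetwise and converges weakly-$*$ to a map $S$ with $\int S\cdot\Phi\geq\tau$.

Fix $j$. Choose smooth functions $f_{(n)}$, supported over $B_{2r_j}\setminus\Gamma$, such that
\[
r_j^2S[f_{(n)}](r_j\,\cdot)\to S^j\ \text{ in }L^1,\qquad|\nabla f_{(n)}|\leq Cr_j^{-2},\qquad\sup|f_{(n)}|\to0.
\]
By \eqref{e:green} and the symmetry of $\bfrak$,
\[
\bfrak(f_{(n)},f')=\int\vphi_{f'}\cdot S[f_{(n)}]\qquad\text{for every }f'\in H^J(\Sigma).
\]
So $\bfrak(f_{(n)},\cdot)$ is bounded in $H^{-J}$, and $\vphi_{f_{(n)}}$ is uniformly bounded by \eqref{e:response}. If $f'$ vanishes on $\Cbf_{50r_j}$, then $\bfrak(f_{(n)},f')\to0$ by \eqref{e:HB}. By \eqref{e:green}, $\vphi_{f_{(n)}}\to0$ weakly on $B_1\setminus B_{50r_j}$. The equation in \eqref{e:response} upgrades this to convergence in $L^1$.

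Take $n=n(j)$ large and put $G^j=\vphi_{f_{(n)}}(r_j\,\cdot)$. We may then assume that $\|G^j\|_{L^1(B_{200}\setminus B_{50})}\to0$, and that the rescaled sources converge weakly-$*$ to $S$. Let $M_j=\max\{1,\|G^j\|_{L^1(B_{200})}\}$, and pass to a subsequence with $1/M_j\to\kappa\in[0,1]$.

For each $j$, approximate $f_{(n)}$ in $H^J$ by an element of $X$, and approximate its Jacobi field in $L^1$ by a quotient \eqref{e:quotient} with $\tau_\nu$ very small. Rescale the resulting pairs of minimizers by $100r_j$. Proposition \ref{prop:mean} bounds their normalized differences uniformly, and Lemma \ref{lem:limit} applies with $\bar\sigma\leq C\kappa$. Thus $G^j/M_j$ converges in $L^1(B_{100})$ to a map
\[
G=\zeta_1\one+\zeta_2e+G^\perp,
\]
where $\zeta_1$ and $\zeta_2$ have bounded Laplacians. The map $G$ vanishes outside $B_{50}$. By \eqref{e:response}, $\Delta G=\kappa S$ off $\{P=0\}$, a set of measure zero. Therefore
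\[
Q\Delta\zeta_1=\kappa\,S\cdot\one,\qquad\Delta\zeta_2=\kappa\,S\cdot e\qquad\text{in }B_{100}.
\]

If $\kappa=0$, then $\zeta_1$ and $\zeta_2$ are harmonic and $|G^\perp|$ is subharmonic. All three have compact support, so $G=0$. But $\|G\|_{L^1}=1$ in this case, a contradiction. If $\kappa>0$, write $\Phi=\ell_1\one+\ell_2e$. Then
\[
\kappa\int S\cdot\Phi=\int Q\ell_1\Delta\zeta_1+\ell_2\Delta\zeta_2=0,
\]
which is again a contradiction.
\end{proof}

\subsection{Conclusion of Theorem \ref{thm:reduction}(ii)}
Give $\mathcal P$ the norm of $L^1(B_2)$. Since $|\Phi|^2=Q\ell_1^2+\ell_2^2$, we have
\begin{equation}\label{e:slow}
\fint_{B_\theta}|\Phi|\geq c\theta\|\Phi\|\qquad\text{for all }\theta\leq1.
\end{equation}
We choose small parameters in the following order: $\theta$, then $\delta$ from Proposition \ref{prop:persist}, then $\eps$, then $r=r_j$, and finally $\tau$. We take $r$ so small that $w_{0,r}\in\Cscr_k(\eps/2)$, and that its doubling index at $0$ is within $\delta/2$ of $k$ at all scales up to $20$.

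Apply Proposition \ref{prop:runge} to a basis of $\mathcal P$, and approximate the resulting functions in $H^J$ by rational combinations of the $f_j$. This gives a rational subspace $\mathcal V$ of dimension $2m+2$ and a linear isomorphism $s\mapsto\Phi_s$ from $\mathcal V$ to $\mathcal P$ such that
\begin{equation}\label{e:V}
\|\vphi_{f_s}(r\,\cdot)-\Phi_s\|\leq\theta^{m+2}\|\Phi_s\|,\qquad\|f_s\|_{C^1(\Cbf_{50r})}\leq\tau\|\Phi_s\|.
\end{equation}
By Lemma \ref{lem:choice}(ii) there are $t_\nu=t+\tau_\nu s_\nu\in E'$ with
\[
\tau_\nu\downarrow0,\qquad s_\nu\to s\ \text{ in }\mathcal V,\qquad\|\Phi_s\|=1,\qquad\dist(\pi(t_\nu),\pi(t))=o(\tau_\nu).
\]

Apply to $T(t_\nu)$ and $g_{t_\nu}$ the translation and vertical shear that move $q(t_\nu)$ to the origin and make $\pi(t_\nu)$ horizontal. This changes the graph in $C^0$, and the metric in $C^1$, by $o(\tau_\nu)$. Then rescale both this graph and $T$ by $r$. Fix $\nu$ large, and call the results $(g',w')$ and $(g,w)$.

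Both maps lie in $\Cscr_k(\eps)$. Both have a flat singular point of order $k$ at the origin, with horizontal tangent plane. They also satisfy \eqref{e:pinch}. Indeed, the upper bound for $N'$ holds for radii in $[10,20]$ by convergence, and then for all smaller radii by Lemma \ref{lem:compact}(ii). If $N'\leq k-\delta$ held at some scale, the same lemma would make the order of $w'$ at most $k-\delta$.

Put $\beta=\|g-g'\|_{C^1}$, so that $\beta\leq C\tau\tau_\nu$ by \eqref{e:V}. As $\nu\to\infty$, the maps $r(w'-w)/\tau_\nu$ converge in $L^1(B_2)$ to $\vphi_{f_s}(r\,\cdot)$. So Proposition \ref{prop:mean}, \eqref{e:slow} and \eqref{e:V} give
\[
D(1)\leq C\tau_\nu/r,\qquad D(\theta)\geq c\theta\tau_\nu/r,
\]
with constants that depend only on $m,Q,k$. Our choice of $\theta$ and $\tau$ therefore ensures that
\[
D(\theta)\geq\theta^{5/4}D(1)>0,\qquad\beta\leq\tfrac\delta2D(1).
\]

We claim that $D(\theta^{n+1})\geq\theta^{5/4}D(\theta^n)$ for every $n\geq0$. Suppose that this holds up to $n$, and put $\rho=\theta^n$. By \eqref{e:flatdecay},
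\begin{equation}\label{e:final}
\rho^{5/4}D(1)\leq D(\rho)\leq C\eps\rho^{3/2}.
\end{equation}
Hence $\beta\leq C\eps\rho^{1/4}$. Since $g(0)$ is Euclidean, \eqref{e:flatdecay} shows that $w_{0,\rho}$ and $w'_{0,\rho}$ both lie in $\Cscr_k(C\eps\rho^{1/4})$. For this pair, the quantity $\sigma$ in \eqref{e:sigma} is at most
\[
\rho\beta+C\eps\rho^{1/4}\beta\leq2\rho^{1/4}\beta\leq\delta\,D(\rho)/\rho.
\]
So Proposition \ref{prop:persist} applies to it, and gives the claim for $n+1$.

Thus \eqref{e:final} holds for $\rho=\theta^n$ and all $n$. Letting $n\to\infty$ gives $D(1)=0$, a contradiction. This proves Theorem \ref{thm:reduction}, and with it Theorem \ref{thm:main}. \qed

\end{document}
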